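# Optimal Hölder regularity for the porous medium equation with exponent close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal regularity of nonnegative solutions of $u_t=\Delta u^m$ in every dimension $n\ge2$, for all $m>1$ sufficiently close to $1$. The pressure is Hölder continuous with exactly the anomalous exponent of the Aronson–Graveleau focusing solution. No symmetry, convexity or nondegeneracy is assumed. We also show that, at every free boundary point, the rescalings with this exponent converge to a unique limit, which is either zero or a radial focusing solution. In particular, every nonradial self-similar singularity has a strictly larger exponent. The main tool is a new monotonicity formula, for a functional that is constant on the focusing solutions.

## 1. Introduction

Let $u\ge0$ be a bounded solution of the porous medium equation

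$$\partial_tu=\Delta u^m,\qquad m>1,\tag{1.1}$$

in an open subset of $\mathbf R^{n+1}$, and let $p=\frac m{m-1}u^{m-1}$ be its *pressure*. The *optimal Hölder exponent* is the supremum of those $\beta\le1$ for which every such pressure is locally $\beta$-Hölder continuous in space.

For $n=1$ this exponent is $1$, by Aronson [4]. For $n\ge2$ it is smaller. Aronson–Graveleau [7] found radial solutions, with pressures $P_c$, that vanish in a ball shrinking to a point at time $0$ and satisfy

$$P_c(\lambda x,\lambda^{2-\varepsilon}t)=\lambda^\varepsilon P_c(x,t),\qquad P_c(x,0)=c|x|^\varepsilon .$$

The number $\varepsilon=\varepsilon(n,m)<1$ is a nonlinear eigenvalue for which no formula is known. Whether any solution can be less regular than $P_c$ is a long-standing question.

In this paper we show that none can be, provided that $1<m\le m_0(n)$. More precisely, every bounded solution satisfies

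$$|\nabla p^{1/\varepsilon}|+|\partial_tp^{(2-\varepsilon)/\varepsilon}|\le C\quad\text{locally}\tag{1.2}$$

(Theorem 6.1). So the optimal exponent is $\varepsilon$, and it is attained. Moreover, at each free boundary point the rescalings of $p$ converge to a unique $P_c$ with $c\ge0$ (Theorem 7.1). We do not compute $m_0(n)$, and we make no claim for larger $m$.

Hölder continuity with an unspecified exponent is due to Caffarelli–Friedman [11] and DiBenedetto–Friedman [13]. Bénilan [8] used Bernstein's method to bound $\nabla u^m$ when $(m-1)^2(n-1)<1$, and Sun–Yang [18] have recent gradient estimates for all $m$. Caffarelli–Vázquez–Wolanski [12] showed that the pressure becomes Lipschitz after a waiting time. Related local results are in Gianazza–Siljander [14], which also surveys the problem, and in Liu–Wang–Zhou [16]. Estimates for the equation with a source have been stated in terms of the unknown optimal exponent, see Araújo–Maia–Urbano [3]. To our knowledge, no published result determines it for any $m>1$ and $n\ge2$. For *radial* solutions, convergence to $P_c$ at a focusing point was proved by Angenent–Aronson [1].

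Our starting point was the potential theory of Björn–Björn–Gianazza–Siljander [10]. Their Perron solutions in arbitrary bounded domains are continuous solutions of (1.1), by [10, Theorem 6.7]. Estimate (1.2) gives their sharp interior modulus of continuity.

The range near $m=1$ has a particular difficulty. Angenent–Aronson [2] showed that, as $m$ decreases to $1$, a whole sequence of nonradial self-similar solutions bifurcates from $P_c$. Thus singularities need not be radial. At the same time, an argument that loses anything on $P_c$ cannot reach the exponent $\varepsilon$.

We therefore construct a first-order functional that is exactly constant on $P_c$. Building a Lyapunov functional from a family of special solutions is an idea of Zelenyak [20] for equations in one space variable. To handle the angular variables we write the derivative of our functional in two ways. One is exact on radial functions. The other resembles Bernstein's method and uses the Aronson–Bénilan inequality [5]. The two are interpolated according to the angle between $\nabla p$ and the radial direction.

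Section 2 collects known facts. In Section 3 we describe the focusing solution and define the function from which the functional is built. Section 4 contains the central pointwise inequality, which is integrated in Section 5. The optimal regularity is deduced in Section 6, and free boundary points are studied in Section 7. The analysis of an ordinary differential equation is postponed to Appendix A.

## 2. Preliminaries

Let $n\ge2$, $\nu=m-1$, $B_r=B(0,r)$ and $Q_r=B_r\times(-r^2,0)$. By a *solution* we mean the pressure of a nonnegative continuous weak solution of (1.1), as in [10, Definition 2.1]. Where it is positive, a solution is smooth and satisfies

$$p_t=\nu p\Delta p+|\nabla p|^2.\tag{2.1}$$

If $p$ is a solution, then so is $a\,p(bx,ab^2t)$ for all $a,b>0$.

*From now on $\nu>0$ is assumed to be sufficiently small, depending only on $n$.* Constants implied by $O(\cdot)$ depend only on $n$. Except in Section 4 and Appendix A, constants $C$ may depend on $n$ and $m$.

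We call a solution *admissible* if it is smooth in $B_4\times(-4,0]$ and $0<p\le1$ there.

**Lemma 2.1.** *Let $p\le\frac12$ be a solution in $B_5\times(-5,0)$ that is continuous on the closure. Then there are admissible solutions converging to $p$ locally uniformly in $B_4\times(-4,0]$, and with all derivatives where $p>0$.*

*Proof.* Solve (1.1) with the data $u+1/i$ on the parabolic boundary. By [10, Theorems 2.4 and 2.5], the solutions $u_i$ exist, satisfy $1/i\le u_i\le\sup u+1/i$, and converge to $u$ locally uniformly up to time $0$. The rest follows from interior estimates for uniformly parabolic equations [15]. ∎

**Lemma 2.2.** *Every admissible solution satisfies, in $B_2\times[-2,0]$,*

$$p_t\ge\frac{|\nabla p|^2}m-Cp\tag{2.2}$$

*and*

$$|\nabla p|\le Cp^{-1/10}.\tag{2.3}$$

*Proof.* Inequality (2.2) is the local Aronson–Bénilan estimate of Lu–Ni–Vázquez–Villani [17, Theorem 3.3], with their parameter $\alpha$ equal to $m$.

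For (2.3) we follow Bénilan [8]. Let $\mathcal L=\partial_t-\nu p\Delta-2\nabla p\cdot\nabla$ and $W=|\nabla p|^2$. Then

$$\mathcal Lp=-W,\qquad \mathcal LW=2\nu W\Delta p-2\nu p|D^2p|^2\le\frac{\nu nW^2}{2p},$$

and $\mathcal L\log f=\mathcal Lf/f+\nu p|\nabla\log f|^2$ for $f>0$. Let $\zeta$ be a cutoff function that equals $1$ on $B_2\times[-2,0]$ and vanishes near the parabolic boundary. At a positive maximum of $\zeta^2p^{1/5}W$ we have $\nabla\log W=-\frac15\nabla\log p-2\nabla\log\zeta$, and hence

$$0\le\mathcal L\log(\zeta^2p^{1/5}W)\le-\frac W{10p}+\frac C{\zeta^2}+\frac{C\sqrt W}\zeta .$$

As $p\le1$, this gives $\zeta^2W\le C$ at that point, and (2.3) follows. ∎

We will also use that solutions of the Cauchy problem with $p\le C(1+|x|^2)$ are unique, see Bénilan–Crandall–Pierre [9]. For general background, see Vázquez [19].

## 3. The focusing solution

Write $r=|x|$ and $s=\log r$. For a positive radial function with $y=\partial_s\log p$, equation (2.1) reads

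$$\partial_t\log p=\frac p{r^2}\bigl(\nu y_s+A(y)\bigr),\qquad A(y)=my^2+\nu(n-2)y .\tag{3.1}$$

Given $\varepsilon$ and $y>\varepsilon$, we put

$$\alpha=2-\varepsilon,\qquad d=y-\varepsilon,\qquad\rho=1+d^{-2}.$$

**Proposition 3.1.** *There are $\varepsilon\in[1-n\nu,1]$ and smooth functions $h,\xi$ on $(\varepsilon,\infty)$ such that*

$$A-\nu h=d\,\xi,\qquad h\xi'=(y-2)\xi\tag{3.2}$$

*and*

$$h=yd\,(1+O(\sqrt\nu)),\qquad\xi=\frac{y^2}d(1+O(\nu)).\tag{3.3}$$

*Moreover, $\varepsilon=1-\frac14(n-1)\nu+o(\nu)$ as $\nu\to0$.*

The proof is in Appendix A. The limit $m\to1$ of the focusing solutions was studied by Aronson–Gil–Vázquez [6], but we need the uniform estimates (3.3).

Let $y(s)$ be a maximal solution of $y_s=-h(y)$. By (3.3), it decreases from $\infty$ at a finite $s_0$ to $\varepsilon$ at $s=\infty$. For $t<0$ let

$$P(x,t)=\frac{|x|^2}{\alpha|t|\,\xi(y(s))},\qquad s=\log\frac{|x|}{|t|^{1/\alpha}}>s_0,$$

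and let $P=0$ elsewhere. By (3.2),

$$r\partial_r\log P=y,\qquad\partial_t\log P=\frac d{\alpha|t|}=\frac P{r^2}(A-\nu h).$$

So (3.1) holds where $P>0$. At the interface $P\to0$, while $P_r=yP/r$ stays bounded. Thus $\nabla u^m=u\nabla P$ vanishes there, and $P$ is a solution in $\mathbf R^n\times(-\infty,0)$.

Since $\int^\infty(y-\varepsilon)\,ds<\infty$, the function $P$ tends to a positive multiple of $|x|^\varepsilon$ as $t\to0$. Translating $y(s)$, we may assume that $P(x,0)=|x|^\varepsilon$. We set

$$P_c(x,t)=cP(x,ct),\qquad c\ge0.$$

These are self-similar focusing solutions. As the exponent of such solutions is unique [7], they are the Aronson–Graveleau solutions and $\varepsilon=\varepsilon(n,m)$.

The functions $P_c(\cdot,t)$, with $c>0$ and $t<0$, are all the multiples of dilations of $P(\cdot,-1)$. On their positivity sets they are therefore exactly the maximal positive radial functions with $y>\varepsilon$ and $y_s=-h(y)$.

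We now define the function on which everything rests. Let $B>0$ solve $\nu hB'=d\,(2-\xi')B$ on $(\varepsilon,\infty)$ with $B(2)=1$. Let

$$M(y)=(y-\varepsilon)\int_\varepsilon^y\frac{B(\sigma)}{(\sigma-\varepsilon)^2}\,d\sigma\quad\text{for }y>\varepsilon,\qquad M(y)=0\quad\text{for }y\le\varepsilon .$$

For $y>\varepsilon$ put

$$\psi=\frac{\nu M'}M,\qquad\chi=1+\frac{\nu\psi'}{\psi^2},\qquad\gamma=(y-2)\psi,\qquad f=\psi h+\xi,\qquad b=2\varepsilon+\nu n .$$

**Lemma 3.2.** *The function $M$ is well defined and vanishes to infinite order at $\varepsilon$, and*

$$\psi=\frac\rho y(1+O(\sqrt\nu)),\qquad\chi=1+O(\sqrt\nu).\tag{3.4}$$

*Furthermore,*

$$\begin{aligned}(2+\gamma)A-(2d+\nu(y-2))f&=-\chi\psi^2h^2,\\ \nu(2+\gamma)+\psi(\nu y+b)-\psi f-\nu f'&=-2\chi\psi^2h.\end{aligned}\tag{3.5}$$

*Proof.* We have $y(y-2)=d^2-1+O(\nu y)$. Hence (3.2) and (3.3) give

$$2-\xi'=\rho\,(1+O(\sqrt\nu)).$$

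Thus $\beta=B/d^2$ satisfies $\nu\beta'/\beta=(\rho/y)(1+O(\sqrt\nu))$. In particular, $\beta$ decays exponentially in $1/d$ as $d\to0$. As $(y/\rho)'$ is bounded,

$$(\nu\beta y/\rho)'=\beta\,(1+O(\sqrt\nu)).$$

Integrating this and using $\psi=\nu/d+\nu\beta/\int_\varepsilon^y\beta$ yields the first formula in (3.4).

Next, $dM'-M=B$, so $\nu hM''=(2-\xi')(dM'-M)$. Since $\nu^2M''/M=\chi\psi^2$, this says that

$$\chi\psi^2h=(2-\xi')(d\psi-\nu),\tag{3.6}$$

which gives the second formula in (3.4).

Inserting $A=\nu h+d\xi$ turns the left-hand side of the first identity in (3.5) into $-(2h-(y-2)\xi)(d\psi-\nu)$. By (3.2) and (3.6) this equals $-\chi\psi^2h^2$. For the second identity, $\nu h'=A'-\xi-d\xi'$ gives

$$\psi f+\nu f'=\chi\psi^2h+\psi A'-\xi'(d\psi-\nu),$$

while $\nu(2+\gamma)+\psi(\nu y+b)=\psi A'-2(d\psi-\nu)$. Subtract and use (3.6). ∎

Integrating (3.4), we also obtain

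$$M\rho\le Cy^{11/(10\nu)}\quad\text{for }y>\varepsilon,\qquad M\ge y^{n+1}/C\quad\text{for }y\ge2.\tag{3.7}$$

## 4. A differential inequality

Let $p$ be a smooth positive solution, not necessarily radial. We use polar coordinates about an arbitrary centre and regard $p$ as a function on the cylinder $\mathbf R\times S^{n-1}$. The cylinder carries the product metric, the unit vector $e=\partial_s$ and the measure $d\mu=r^{-n}dx$. *In this section $\nabla$, $\operatorname{div}$ and $\Delta$ refer to the cylinder.*

Let

$$Y=\nabla\log p,\qquad y=Y\cdot e,\qquad X=Y-ye .$$

Thus $|Y|=r|\nabla_xp|/p$. Equation (2.1) becomes

$$\partial_t\log p=\frac p{r^2}\Lambda,\qquad\Lambda=\nu\operatorname{div}Y+m|Y|^2+\nu(n-2)y.\tag{4.1}$$

For a small constant $\kappa>0$, define

$$\eta=(1-\kappa)y+\kappa|Y|,\qquad G=\Bigl(\frac p{r^\varepsilon}\Bigr)^{2/\nu}M(\eta),\qquad H=\frac p{r^2}G .$$

Our functional is $\int G\,d\mu$.

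The remaining notation is used only where $\eta>\varepsilon$. *The functions $d,\rho,h,\xi,\psi,\chi,\gamma,f$ and $A$ are now evaluated at $\eta$.* With a second small constant $\delta>0$, let

$$\tau=|Y|(|Y|-y),\qquad Z=Y-\eta e,\qquad z=\frac{\rho\tau}{\delta\eta^2},\qquad\theta=\min\{z,1\},$$

$$w=\psi\nabla\eta,\qquad\tilde w=w+\psi he,$$

$$q_0=2e-4Y,\qquad q_1=-(2+\gamma)Z-fe,\qquad q=\theta q_0+(1-\theta)q_1 .$$

The *flux*, the *dissipation* and the *Aronson–Bénilan defect* are

$$F=w-q,\qquad E=|\tilde w|^2+\theta\rho|Y|^2,\qquad N=\bigl(|Y|^2/m-\Lambda\bigr)_+ .$$

Note that $E=0$ if and only if $X=0$ and $\nabla y=-h(y)e$. In particular, $E=0$ and $F=\xi e$ for $P_c$.

Products containing $G$ or $H$ are set equal to zero where $\eta\le\varepsilon$. The function $M$ vanishes to infinite order at $\varepsilon$, while the other coefficients and their derivatives grow at most like powers of $1/d$. Hence $HF$ is locally Lipschitz.

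**Proposition 4.1.** *There are $\kappa,\delta\in(0,\frac1{100})$ and $c_1,C_1>0$, depending only on $n$, such that*

$$\nu G_t\le\nu\operatorname{div}(HF)-c_1HE+C_1\theta\rho NH\quad\text{a.e.,}\tag{4.2}$$

*and*

$$F\cdot e\ge1-C_1E\quad\text{where }\eta>\varepsilon.\tag{4.3}$$

*Proof.* In this proof $c$ and $C$ depend only on $n$, while $c'$ and $C'$ may also depend on $\kappa$ and $\delta$. We choose $\kappa$ first, then $\delta$, and finally take $\nu$ small.

It suffices to work where $\eta>\varepsilon$. There $|Y|\ge\eta\ge\frac12$ and $y\ge-\kappa|Y|/(1-\kappa)$, so that

$$Z\cdot e=-\frac{\kappa\tau}{|Y|},\qquad|Y|-\eta=\frac{(1-\kappa)\tau}{|Y|},\qquad\tau\le2|Y|^2,\qquad\frac\tau2\le|X|^2\le|Z|^2\le3\tau .\tag{4.4}$$

By (3.3) and (3.4),

$$\frac1d\le\frac{C\sqrt\rho}\eta,\qquad0<\psi h\le f\le C\sqrt\rho\,\eta,\qquad|\gamma|\le C\rho.\tag{4.5}$$

*Step 1. The evolution of $G$.* In an orthonormal frame write

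$$\nabla_iY=(\nabla_i|Y|)\frac Y{|Y|}+\Pi_i,\qquad|\Pi|^2=\sum_i|\Pi_i|^2 .$$

By (4.1), $Y_t=r^{-2}p\,(\nabla\Lambda+\Lambda(Y-2e))$. Take the scalar product with $(1-\kappa)e+\kappa Y/|Y|$ and use $\nabla\operatorname{div}Y=\Delta Y-(n-2)X$. Dropping the curvature term, which has a good sign, we get

$$\frac{r^2}p\eta_t\le\nu\Delta\eta-\nu\kappa\frac{|\Pi|^2}{|Y|}+\bigl(2mY+\nu(n-2)e\bigr)\cdot\nabla\eta+\Bigl(\eta-2+\frac{2\kappa\tau}{|Y|^2}\Bigr)\Lambda .$$

Let

$$g=\nu\nabla\log H=(2+\nu)Y-2(\varepsilon+\nu)e+w,\qquad\mathcal DV=g\cdot V+\nu\operatorname{div}V,$$

so that $\nu\operatorname{div}(HV)=H\,\mathcal DV$ for every vector field $V$. We have

$$\nu G_t=H\Bigl(2\Lambda+\psi\frac{r^2}p\eta_t\Bigr),\qquad\nu\psi\Delta\eta=\mathcal Dw-g\cdot w-(\chi-1)|w|^2 .$$

Therefore

$$\nu G_t\le\nu\operatorname{div}(HF)+H\,(R+\mathcal Dq),\tag{4.6}$$

where

$$R=\Bigl(2+\gamma+\frac{2\kappa\psi\tau}{|Y|^2}\Bigr)\Lambda-\chi|w|^2+w\cdot(\nu Y+be)-S,\qquad S=\nu\kappa\psi\frac{|\Pi|^2}{|Y|}.$$

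We estimate $R_0=R+\mathcal Dq_0$ and $R_1=R+\mathcal Dq_1$ separately.

*Step 2. The estimate of $R_0$.* By (4.1),

$$\mathcal Dq_0=g\cdot(2e-4Y)-4\Lambda+4|Y|^2+O(\nu|Y|^2).$$

Inserting $w=g-2(Y-e)+O(\nu|Y|)$ in $R$, we find that

$$R_0=-a\Lambda+4y-|g|^2-S+O\bigl(\sqrt\nu\,(|g|^2+|Y|^2)\bigr),\qquad a=2-\gamma-\frac{2\kappa\psi\tau}{|Y|^2}.$$

Let $a_0=2-(\eta-2)\rho/\eta$, so that $2-\gamma=a_0+O(\sqrt\nu\rho)$. We claim that $a_0\ge\rho/3$.

- For $\eta\le\frac32$ this holds because $(2-\eta)/\eta\ge\frac13$.
- For $\frac32\le\eta\le2$ we have $\rho\le5$ and $a_0\ge2$.
- For $\eta>2$ we have $\rho\le1+(\eta-1)^{-2}\le\min\{2,\eta/(\eta-2)\}$, and so $a_0\ge1\ge\rho/2$.

It follows that $0\le a\le C\rho$, and hence

$$-a\Lambda\le-a|Y|^2+C\nu\rho|Y|^2+C\rho N.$$

Since $y\le\eta$ and $|Y|^2-\eta^2\ge(1-\kappa)\tau$,

$$a|Y|^2-4y\ge a_0\eta^2-4\eta+\tfrac14\rho\tau-C\sqrt\nu\rho|Y|^2 .$$

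Moreover,

$$a_0\eta^2-4\eta=\eta(\eta-2)(2-\rho)=\frac{\eta^2(\eta-2)^2}{d^2}+O(\nu\rho\eta^2),$$

and $\eta^2/d^2\ge\rho/5$. Altogether,

$$R_0\le-\tfrac12|g|^2-c\rho\bigl((\eta-2)^2+\tau\bigr)+C\sqrt\nu\rho|Y|^2-S+C\rho N.\tag{4.7}$$

*Step 3. The estimate of $R_1$, where $z<1$.* Substitute $Y=\eta e+Z$, so that

$$\Lambda=\nu\eta_s+A+\nu\operatorname{div}Z+m|Z|^2+A'Z\cdot e,\qquad g=\bigl(2d+\nu(\eta-2)\bigr)e+(2+\nu)Z+w .$$

Leave the terms $2\kappa\psi\tau\Lambda/|Y|^2$ and $-S$ of $R$ as they are. Among the other terms of $R_1$, those containing $\operatorname{div}Z$ cancel. Those not containing $Z$ add up to $-\chi|\tilde w|^2$, by the two identities (3.5). Using also $\nu\nabla\gamma=(\nu+(\chi-1)\gamma)w$, we obtain the exact formula

$$R_1=-\chi|\tilde w|^2-(2+\chi\gamma)\,\tilde w\cdot Z-(2+\gamma)|Z|^2+L\,Z\cdot e+\frac{2\kappa\psi\tau}{|Y|^2}\Lambda-S,\tag{4.8}$$

where

$$L=(2+\gamma)(\nu\eta+b)-(2+\nu)f+(2+\chi\gamma)\psi h .$$

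By (4.4) and (4.5), $|L\,Z\cdot e|\le C\kappa\rho^2\tau$. Also,

$$\frac{2\kappa\psi\tau}{|Y|^2}\Lambda\le C\kappa\rho\tau+C\nu z|\nabla Y| .$$

If $|\eta-2|\le\frac14$, then $\rho\le C$ and $|\gamma|\le\frac12$, and

$$4\chi(2+\gamma)-(2+\chi\gamma)^2=4-\gamma^2+O(\sqrt\nu)\ge3 .$$

So in this range the first three terms in (4.8) form a uniformly negative definite quadratic form. We fix $\kappa$ so small that the errors $C\kappa\tau$ are absorbed. For other $\eta$ we use Young's inequality. The result is

$$R_1+S-C\nu z|\nabla Y|\le\begin{cases}-c\,(|\tilde w|^2+\tau),&|\eta-2|\le\frac14,\\[2pt]-\frac12|\tilde w|^2+C\rho^2\tau,&|\eta-2|>\frac14.\end{cases}\tag{4.9}$$

*Step 4. Interpolation.* Let $K=\theta\rho|Y|^2$, so that $E=|\tilde w|^2+K$. By (4.7) and (4.9), almost everywhere

$$R+\mathcal Dq=\theta R_0+(1-\theta)R_1+\nu\nabla\theta\cdot(q_0-q_1)\le I+J-S+C\theta\rho N .$$

Here $I$ is $(1-\theta)$ times the right-hand side of (4.9), plus $\theta$ times the first three terms on the right in (4.7). Further, $J=0$ where $z\ge1$, and

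$$J=C\nu z|\nabla Y|+\nu|\nabla z|\,|q_0-q_1|\quad\text{where }z<1 .$$

We first show that

$$I\le-c'\bigl(\theta|g|^2+(1-\theta)|\tilde w|^2+K\bigr).\tag{4.10}$$

Suppose that $|\eta-2|>\frac14$. As $|Y|\le\eta+\sqrt{2\tau}$, we have $(\eta-2)^2+\tau\ge c|Y|^2$. So (4.7) contributes $-cK$, with $c$ independent of $\delta$. Where $z<1$ we have $\rho^2\tau=\delta z\rho\eta^2\le\delta K$. We fix $\delta$ so small that $C\delta\le c/2$, and (4.10) follows in this case.

Suppose that $|\eta-2|\le\frac14$. Then (4.7) and (4.9) together contribute $-c\tau+C\sqrt\nu K$. Considering $z<1$ and $z\ge1$ separately shows that $K\le C'\tau$. So (4.10) holds again.

By (4.5), $|\tilde w-g|\le C\sqrt\rho\,|Y|$, whence $\theta|\tilde w|^2\le2\theta|g|^2+CK$. Thus (4.10) gives $I\le-c'E$.

It remains to estimate $J$ where $z<1$. There $|Y|\le2\eta$ and $|q_0-q_1|\le C\sqrt\rho\,\eta$. From

$$\nabla_i\eta=\frac\eta{|Y|}\nabla_i|Y|+(1-\kappa)\,e\cdot\Pi_i$$

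we get $|\nabla Y|\le C(|\nabla\eta|+|\Pi|)$. Since $\Pi_i\perp Y$, we have $|e\cdot\Pi_i|\le|X||\Pi_i|/|Y|$, and so

$$|\nabla_i\tau|=\Bigl|\frac{2\tau}{|Y|}\nabla_i|Y|-|Y|\,e\cdot\Pi_i\Bigr|\le\frac{2\tau}\eta|\nabla Y|+\sqrt{2\tau}\,|\Pi| .$$

Together with $|\rho'|\le2\rho/d$ and (4.5), this yields

$$|\nabla z|\le C'\frac{\sqrt\rho}\eta\bigl(z|\nabla\eta|+\sqrt z\,|\Pi|\bigr),\qquad J\le C'\nu\rho\bigl(z|\nabla\eta|+\sqrt z\,|\Pi|\bigr).$$

Now $S\ge c'\nu\rho|\Pi|^2/\eta^2$ and $\rho|\nabla\eta|\le C\eta(|\tilde w|+\rho\eta)$. By Young's inequality,

$$J\le S+C'\nu\,(|\tilde w|^2+z\rho\eta^2)\le S+C'\nu E .$$

For small $\nu$ we conclude that $R+\mathcal Dq\le-c_1E+C\theta\rho N$. With (4.6) this proves (4.2).

*Step 5. The flux.* We have

$$F=\tilde w+\xi e+(2+\gamma)Z+\theta(q_1-q_0).$$

Here $\xi\ge3$ by (3.3). Moreover, $|(2+\gamma)Z\cdot e|\le C\rho\tau\le CK$ and $\theta|q_1-q_0|\le C\theta\rho|Y|\le CK$. As $|\tilde w|\le1+E$, inequality (4.3) follows. ∎

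We record that the flux can be integrated without using second derivatives of $p$. Since $\nu H_s=Hg\cdot e$, every compactly supported smooth function $\phi$ of $s$ satisfies

$$\int\phi\,HF\cdot e\,d\mu=\int H(\phi k-\nu\phi_s)\,d\mu,\qquad k=2(\varepsilon+\nu)-(2+\nu)y-q\cdot e .\tag{4.11}$$

Here $k$ is a continuous function of $Y$, and $|k|\le C\rho|Y|$.

## 5. The monotonicity formula

Apart from the defect $N$, Proposition 4.1 says that $\int G\,d\mu$ decreases. The following local version does not involve the initial value of this integral.

**Theorem 5.1.** *Let $p$ be admissible, and form $G$, $H$ and $E$ with any centre $x_0\in B_1$. Then*

$$\sup_{-1\le t\le0}\int_{B(x_0,1/2)}G\,d\mu+\int_{-1}^0\!\int_{B(x_0,1/2)}HE\,d\mu\,dt\le C(n,m).\tag{5.1}$$

*Proof.* We work where $r\le1$ and $-2\le t\le0$. As $p$ is smooth and positive, $G$ vanishes near $r=0$. By (2.3), $|Y|\le Crp^{-11/10}$. Hence (3.7) gives

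$$G\rho\le Cp^{3/(4\nu)}r^{-1/\nu},\qquad H\rho|Y|\le Cp^{1/(2\nu)}r^{-1-1/\nu}.\tag{5.2}$$

By (2.2), $N\le Cr^2/p$. Where $p/r^2$ exceeds a large constant, the last term in (4.2) is therefore at most $\frac12c_1HE$. Elsewhere it is at most $CG\rho\le Cr$, by (5.2). Thus

$$G_t\le\operatorname{div}(HF)-\frac{c_1}{2\nu}HE+Cr.\tag{5.3}$$

Let $\zeta_0(r)$ be a cutoff function, equal to $1$ for $r\le\frac12$ and supported in $r<1$. Put

$$\zeta=(t+2)^j(1+\sqrt r)\,\zeta_0,\qquad j=1+1/\nu .$$

Then

$$\frac d{dt}\int\zeta G\,d\mu\le\int\zeta_tG\,d\mu-\int\zeta_s\,HF\cdot e\,d\mu-\frac{c_1}{2\nu}\int\zeta HE\,d\mu+C .$$

The part of $\zeta_s$ in which $\zeta_0$ is differentiated contributes a bounded amount, by (4.11) and (5.2). The other part lies between $\frac14\sqrt r\,\zeta$ and $\frac14\zeta$. By (4.3), it contributes at most

$$-\frac14\int\sqrt r\,\zeta H\,d\mu+C_1\int\zeta HE\,d\mu .$$

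For small $\nu$ we have $C_1\le c_1/(4\nu)$, so the second of these terms is absorbed.

Where $(t+2)p\ge4jr^{3/2}$,

$$\zeta_tG=\frac{jr^2}{(t+2)p}\,\zeta H\le\frac14\sqrt r\,\zeta H .$$

Elsewhere (5.2) gives $\zeta_tG\le C(t+2)^{1/\nu}G\le Cr$. Consequently,

$$\frac d{dt}\int\zeta G\,d\mu+\frac{c_1}{4\nu}\int\zeta HE\,d\mu\le C .$$

Since $\zeta=0$ at $t=-2$, integration in time concludes the proof. ∎

## 6. Optimal regularity

**Theorem 6.1.** *For every $n\ge2$ there is $m_0(n)>1$ with the following property. Let $1<m\le m_0(n)$, and let $\varepsilon=\varepsilon(n,m)$ be the Aronson–Graveleau exponent. If $p\le1$ is a solution in $Q_1$, then*

$$|\nabla p^{1/\varepsilon}|+|\partial_tp^{(2-\varepsilon)/\varepsilon}|\le C(n,m)\quad\text{in }Q_{1/2}.\tag{6.1}$$

*In particular, for $(x,t),(x',t')\in Q_{1/2}$,*

$$|p(x,t)-p(x',t')|\le C\bigl(|x-x'|^\varepsilon+|t-t'|^{\varepsilon/(2-\varepsilon)}\bigr).\tag{6.2}$$

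*Neither exponent in (6.2) can be increased.*

By scaling, the corresponding local estimates hold for every bounded solution in any open set. Before proving the theorem, we extract pointwise information from (5.1) by varying the centre.

**Lemma 6.2.** *If $p$ is admissible, then for all $x,x'\in B_{5/8}$ and $t,t'\in[-1,0]$,*

$$p(x,t)\le C\bigl(p(x',t')+|x-x'|^\varepsilon+|t-t'|^{\varepsilon/\alpha}\bigr).\tag{6.3}$$

*Proof.* Fix $t$, and let $L\ge2\sqrt n$ be a large constant. Consider a ball $B=B(x_1,\varrho)$ with $x_1\in B_{3/4}$ and $\varrho\le1/(4(L+1))$. We use the $2n$ centres $x_1\pm L\varrho e_i$, where $e_i$ are the coordinate vectors. On $B$, the distance to each of them is comparable to $L\varrho$. For each $x\in B$, one of these centres $x_0$ satisfies

$$(x-x_0)\cdot\nabla p(x)\ge\frac{L\varrho}{2\sqrt n}|\nabla p(x)| .$$

If $\varrho|\nabla p|\ge4\sqrt n\,p/L$ at $x$, then for this centre $\eta\ge y\ge\max\{2,\varrho|\nabla p|/p\}$. So (3.7) gives

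$$p^{2/\nu}\bigl(\varrho|\nabla p|/p\bigr)^{n+1}\le C_L\,\varrho^{2\varepsilon/\nu}G .$$

Let $v=p^{\sigma}$ with $\sigma=2/((n+1)\nu)\ge1$. At the remaining points of $B$ we have $\varrho|\nabla v|\le Cv/L$. Hence, by (5.1),

$$\Bigl(\varrho^{-n}\int_B(\varrho|\nabla v|)^{n+1}dx\Bigr)^{1/(n+1)}\le C_L\,\varrho^{\varepsilon\sigma}+\frac CL\sup_Bv,$$

where $C$ is independent of $L$. By Morrey's inequality, the left-hand side controls the oscillation of $v$ in $B$. Choosing $L$ large, we get $\sup_Bv\le2\inf_Bv+C\varrho^{\varepsilon\sigma}$. As $p\le1$, it follows that

$$p(x,t)\le2p(x',t)+C|x-x'|^\varepsilon\quad\text{for all }x,x'\in B_{3/4}.\tag{6.4}$$

Next let $x_1\in B_{5/8}$ and $-1\le t_1<t_2\le0$. By (2.2), $p(x_1,t_1)\le Cp(x_1,t_2)$. For the opposite direction, let $C_2\ge64$ be large, $C_3=(2n+4)C_2$ and

$$\lambda=p(x_1,t_1)+\bigl(2C_3(t_2-t_1)\bigr)^{\varepsilon/\alpha}.$$

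We claim that $p(x_1,t_2)\le2C_2\lambda$. This is trivial if $\lambda\ge1$. If $\lambda<1$, consider

$$\bar p(x,t)=C_2\lambda\,\frac{1+\lambda^{-2/\varepsilon}|x-x_1|^2}{1-C_3\lambda^{-\alpha/\varepsilon}(t-t_1)} .$$

A direct computation shows that $\bar p$ is a supersolution of (2.1) in $B(x_1,\frac18)\times[t_1,t_2]$. It is at least $1$ on the lateral boundary. By (6.4), it dominates $p$ at time $t_1$ if $C_2$ is large. The comparison principle proves the claim, and (6.3) follows. ∎

*Proof of Theorem 6.1.* By translation, scaling and Lemma 2.1, it is enough to prove (6.1) in $B_{1/2}\times[-\frac12,0]$ for admissible $p$. Let $(x_0,t_0)$ be a point of this set and $\lambda=p(x_0,t_0)$. By (6.3), the solution

$$\tilde p(x,t)=\lambda^{-1}p(x_0+\lambda^{1/\varepsilon}x,\;t_0+\lambda^{\alpha/\varepsilon}t)$$

lies between two positive constants in a cylinder $B_c\times(-c,0]$. These constants and $c$ depend only on $n$ and $m$. The interior estimates for uniformly parabolic equations [15] bound $\nabla\tilde p$ and $\tilde p_t$ at the origin. This means that

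$$|\nabla p|\le Cp^{1-1/\varepsilon}\quad\text{and}\quad|p_t|\le Cp^{1-\alpha/\varepsilon}$$

at $(x_0,t_0)$, which is (6.1). Estimate (6.2) follows because $\varepsilon\le1$.

For the sharpness, note that $P(x,0)=|x|^\varepsilon$, and that $P(x,t)=0$ at a point where $|x|$ is a fixed multiple of $|t|^{1/\alpha}$. ∎

**Corollary 6.3.** *Let $1<m\le m_0(n)$. If $p$ is a solution in $\mathbf R^n\times(-\infty,0)$ and $\sup_{B_R\times(-R^\alpha,0)}p=o(R^\varepsilon)$ as $R\to\infty$, then $p$ is constant.*

*Proof.* Let $0<a<1$. For large $R$, the solution $p(Rx,R^\alpha t/a)/(aR^\varepsilon)$ is at most $1$ in $Q_1$. Applying (6.1) and letting $R\to\infty$ gives $|\nabla p^{1/\varepsilon}|\le Ca^{1/\varepsilon}$ everywhere. So $p$ does not depend on $x$, and then by the equation it does not depend on $t$. ∎

The solution $P$ shows that $o(R^\varepsilon)$ cannot be replaced by $O(R^\varepsilon)$.

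## 7. Behaviour at free boundary points

By Theorem 6.1, a bounded solution in $Q_1$ extends continuously to $t=0$ near the origin. The next result describes it near any of its zeros, which we place at the origin.

**Theorem 7.1.** *Let $1<m\le m_0(n)$, and let $p$ be a bounded solution in $Q_1$ with $p(0,0)=0$. Then there is $c\ge0$ such that*

$$p_\lambda(x,t):=\lambda^{-\varepsilon}p(\lambda x,\lambda^{2-\varepsilon}t)\longrightarrow P_c(x,t)\quad\text{as }\lambda\to0,$$

*locally uniformly in $\mathbf R^n\times(-\infty,0]$. In particular, $p(x,0)=c|x|^\varepsilon+o(|x|^\varepsilon)$.*

*Proof.* After scaling, we may assume that $p$ is as in Lemma 2.1, with admissible approximations $p^i$. We take the origin as centre and let $G=H=0$ where $p=0$. By Fatou's lemma, (5.1) holds for $p$.

Along the segment from $(x,t)$ to $(0,0)$, inequality (2.2) gives $\frac d{dt}p^i\ge-\frac m4|\dot x|^2-Cp^i$. Integrating and letting $i\to\infty$, we obtain

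$$p(x,t)\le C|x|^2/|t|\qquad\text{for }|x|\le1,\ -1\le t<0.\tag{7.1}$$

The bounds (6.1) and (7.1), and both integrals in (5.1), are invariant under $p\mapsto p_\lambda$. In particular, the family $p_\lambda$ is precompact.

*Step 1. Every limit is some $P_c$.* Let $p_*$ be a subsequential limit. It is a solution satisfying (7.1) for all $x$ and all $t<0$. By (2.2), it is nondecreasing in time, so the corresponding $u_*^m(\cdot,t)$ is subharmonic.

The convergence is smooth where $p_*>0$. The integrals in (5.1) are finite, so their parts over shrinking neighbourhoods of the origin tend to zero. Hence, for $p_*$,

$$HE=0\quad\text{for }t<0,\qquad G(\cdot,0)=0.\tag{7.2}$$

Fix $t<0$ with $p_*(\cdot,t)\not\equiv0$. By (7.1), $p_*/r^\varepsilon\to0$ as $r\to0$. So there is a point where $p_*>0$ and $\eta\ge y>\varepsilon$. By (7.2), near every such point

$$\nabla\log p_*=ye,\qquad\nabla y=-h(y)e$$

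on the cylinder. Thus $p_*(\cdot,t)$ agrees near that point with some $P_c(\cdot,t')$, where $c>0$ and $t'<0$.

The set where these two functions have the same value and gradient is open and closed in the connected set $\{P_c(\cdot,t')>0\}$. So they agree throughout that set. In the remaining ball $p_*(\cdot,t)=0$, by subharmonicity.

Uniqueness for the Cauchy problem now gives

$$p_*(\cdot,t+\sigma)=P_c(\cdot,t'+\sigma)\quad\text{for }0\le\sigma\le\min\{|t|,|t'|\}.$$

The case $|t'|<|t|$ contradicts (7.1), and the case $|t'|>|t|$ contradicts $G(\cdot,0)=0$. Hence $p_*=P_c$ on $[t,0]$. If instead $p_*(\cdot,t)\equiv0$, the same holds with $c=0$. Since $c$ is determined by $p_*(\cdot,0)$ and $t$ was arbitrary, $p_*=P_c$.

*Step 2. The constant $c$ is unique.* Let $\phi\ge0$ be smooth and supported in $1<r<2$, with $\int\phi\,dr/r=1$. Put $\phi^\lambda(r)=\phi(r/\lambda)$ and

$$\Phi(\lambda)=\int_{-1/2}^0\int H\bigl(\phi^\lambda k-\nu\phi^\lambda_s\bigr)\,d\mu\,dt .$$

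For small $\lambda_1<\lambda_2$, the function

$$\zeta(r)=\int_0^r(\phi^{\lambda_1}-\phi^{\lambda_2})\,\frac{dr'}{r'}$$

takes values in $[0,1]$ and is supported in $\lambda_1\le r\le2\lambda_2$. Test (5.3) for $p^i$ with $\zeta$, use (4.11), and let $i\to\infty$, which is justified by (5.2). We get

$$\Phi(\lambda_1)\le\Phi(\lambda_2)+C\int\zeta\,p(\cdot,-\tfrac12)^{3/(4\nu)}r^{-1/\nu}\,d\mu+C\lambda_2\le\Phi(\lambda_2)+C\lambda_2,$$

where the last step uses (7.1). Hence $\Phi(\lambda)$ has a limit in $[-\infty,\infty)$ as $\lambda\to0$.

On the other hand, by scaling, $\Phi(\lambda)$ is the integral of $H(\phi k-\nu\phi_s)$, formed with $p_\lambda$, over $-\frac12\lambda^{-\alpha}<t<0$. For $1\le r\le2$, estimates (6.1) and (7.1) give

$$|Y|\le Cp_\lambda^{-1/\varepsilon},\qquad p_\lambda\le\frac C{1+|t|}.$$

By (3.7), the integrand is therefore bounded by $Cp_\lambda^2\le C(1+|t|)^{-2}$. If $p_\lambda\to P_c$ along a sequence, then dominated convergence and (4.11) show that, along this sequence,

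$$\Phi(\lambda)\to c^{2/\nu}\Phi_*,\qquad\Phi_*=\int_{-\infty}^0\int\phi\,H\xi\,d\mu\,dt\in(0,\infty),$$

where $\Phi_*$ is formed with $P$. Thus $c$ does not depend on the sequence. ∎

**Corollary 7.2.** *Let $1<m\le m_0(n)$ and $0<\beta<2$. Let $p\not\equiv0$ be a solution in $\mathbf R^n\times(-\infty,0)$ that is bounded in $Q_1$ and satisfies*

$$p(\lambda x,\lambda^{2-\beta}t)=\lambda^\beta p(x,t)\quad\text{for all }\lambda>0 .$$

*Then $\beta\ge\varepsilon$, with equality only if $p=P_c$ for some $c>0$.*

*Proof.* We have $p(0,0)=0$. If $\beta<\varepsilon$, then (6.2) gives $\lambda^\beta p(x,t)\le C(x,t)\lambda^\varepsilon$ as $\lambda\to0$, so $p\equiv0$. If $\beta=\varepsilon$, then $p_\lambda=p$, and Theorem 7.1 applies. ∎

In particular, in this range of $m$ the nonradial solutions of Angenent–Aronson [2] all have exponents strictly larger than $\varepsilon$.

## Appendix A. Proof of Proposition 3.1

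Let $\varepsilon\in[1-n\nu,1]$ be a parameter. Write $h=yd(1+\omega)$ and define $\xi$ by the first equation in (3.2). The second equation is then equivalent to

$$\nu d^2y(1+\omega)\,\omega'=T(y)+\omega\bigl(dA'-A+\nu d(y-2)-\nu(2+\omega)d^2\bigr),\tag{A.1}$$

where

$$T(y)=\bigl(2m(1-\varepsilon)-\nu(n-\varepsilon)\bigr)y+\nu(2-\varepsilon)(n-2+\varepsilon).$$

For $y>\varepsilon$ and $|\omega|\le\frac12$, this takes the form

$$\nu d^2(1+\omega)\,\omega'=\frac{T(y)}y+\omega\bigl(y-2+O(\nu y)\bigr),\qquad\frac{T(y)}y=O(\nu).\tag{A.2}$$

Fix $0<\sigma<\frac14$. Let $\omega_-$ be the solution with $\omega_-(\varepsilon+\sigma)=0$, continued to the right. Let $\omega_+$ be the solution with $\omega_+(1/\sigma)=0$, continued to the left.

Where $|y-2|\ge\sqrt\nu$, the coefficient of $\omega$ in (A.2) has the sign of $y-2$ and modulus at least $\frac12\sqrt\nu$. So a bound $|\omega|\le C\sqrt\nu$, with a suitable $C=C(n)$, is preserved as $y$ moves towards $2$ from either side. Where $|y-2|\le\sqrt\nu$, we have $|\omega'|\le C+C|\omega|/\sqrt\nu$, and Gronwall's inequality applies. Hence both solutions exist up to $y=2$ and are $O(\sqrt\nu)$, uniformly in $\sigma$ and $\varepsilon$.

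If $\varepsilon=1$, then $T=-\nu(n-1)(y-1)<0$, and so $\omega_-(2)<0<\omega_+(2)$. If $\varepsilon=1-n\nu$, then $T>0$ and these inequalities are reversed. By continuity, $\omega_-(2)=\omega_+(2)$ for some intermediate $\varepsilon$.

Letting $\sigma\to0$ along a subsequence, we obtain $\varepsilon\in[1-n\nu,1]$ and a solution $\omega=O(\sqrt\nu)$ of (A.1) on $(\varepsilon,\infty)$. This proves (3.2) and (3.3).

Finally, let $\nu\to0$ along a sequence for which $T(2)/(2\nu)$ converges to a number $a$. By (A.2), a subsequence of the functions $\zeta\mapsto\nu^{-1/2}\omega(2+\sqrt\nu\,\zeta)$ converges to a bounded solution of $\hat\omega'=a+\zeta\hat\omega$ on $\mathbf R$. Multiplying by $\exp(-\zeta^2/2)$ and integrating over $\mathbf R$ gives $a=0$. Since

$$T(2)=4(1-\varepsilon)-(n-1)\nu+O(\nu^2),$$

the expansion of $\varepsilon$ follows. ∎
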